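\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\rev}[1]{\overleftarrow{#1}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\e}{\operatorname{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\lessapprox}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
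\newcommand{\vt}{\vartheta}

\begin{document}

\title{Primes whose reverse has at most two prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rev a$ be the integer obtained by reading the base $b$ digits of $a$
backwards. We prove the analogue of Chen's theorem for this operation in all
but finitely many bases: if $b$ is large enough, there are infinitely many
primes $p$ such that $\rev p$ has at most two prime factors. We also prove that
in every base $b\ge2$, and for all large $n$, there are $\gg_b b^n/n^2$
integers $a$ with $n$ digits such that
$$\max\{\Omega(a),\Omega(\rev a)\}\le3 .$$
In base $2$ this improves the bound $8$ of Dartyge, Martin, Rivat, Shparlinski
and Swaenepoel. For large $b$ the bound $3$ can be replaced by $2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Notations}

The letter $p$ is reserved for primes. We write $\Omega(d)$ and $\omega(d)$ for
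the number of prime factors of $d$ with and without multiplicity, $P^-(d)$ for
the least of them, $\varphi$ for Euler's function and $\gamma_0$ for Euler's
constant. We put $\T=\mathbb R/\Z$ and $\e(x)=\exp(2\pi ix)$, and $\|x\|$ is
the distance from $x$ to $\Z$. The relation $m\sim M$ means $M\le m<2M$, and
$\E$ denotes an average.

The main parameter $N$ tends to infinity. Implied constants, and the positive
constant $c$ (which may change from line to line), may depend on the bases and
on the other fixed parameters unless we say otherwise. We write $U\la V$ if
$|U|\ll_\eps N^\eps V$ for every $\eps>0$.

\section{Introduction}

\subsection{Motivation and set-up}

Let $b\ge2$ and let $\eps_j(a)$ be the digits of $a\ge 0$ in base $b$. We put
$$
R_n(a)=\sum_{j=0}^{n-1}\eps_j(a)\,b^{n-1-j},
$$
and we write $\rev a=R_n(a)$ when $a$ has exactly $n$ digits. One expects
infinitely many \emph{reversible primes}, that is, primes $p$ for which
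$\rev p$ is prime too. This is not known in any base. The question resembles
the twin prime conjecture, where Chen~\cite{Chen} showed that
$\Omega(p+2)\le2$ infinitely often.

Dartyge, Martin, Rivat, Shparlinski and Swaenepoel~\cite{DMRSS} applied a
two-dimensional sieve to the products $a\rev a$ in base $2$. They found
$\gg2^n/n^2$ integers $a$ with $n$ bits such that
\begin{equation}\label{eq:eight}
\max\{\Omega(a),\Omega(\rev a)\}\le8 .
\end{equation}
Dartyge, Rivat and Swaenepoel~\cite{DRS} later obtained, in every base,
$\gg b^n/n^2$ primes with $n$ digits such that $\Omega(\rev p)\le\Omega_b$.
Here $\Omega_2=228$, $\Omega_{10}=1378$, and $\Omega_b\le539\,b^2$ for large
$b$. For reversed primes in arithmetic progressions and for applications, we
refer to \cite{BS,CJ,HJ}. For palindromes, Tuxanidy and Panario~\cite{TP} have
reached six prime factors, improving on Col~\cite{Col}.

\subsection{Main results}

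\subsubsection{Reverses of primes}

\begin{theorem}\label{thm:chen}
There exists $b_0$ such that, in every base $b\ge b_0$, there are infinitely
many primes $p$ with $\Omega(\rev p)\le2$.
\end{theorem}

Replacing $2$ by $1$ would give infinitely many reversible primes, which we
are not able to do. Our proof shows that the exceptional bases form a finite
set, but it gives no value of $b_0$. It also does not give a lower bound of the
expected order for the number of these primes.

\subsubsection{Reversible almost primes}

The next result holds in all bases and for all large lengths.

\begin{theorem}\label{thm:three}
Let $b\ge2$ and $k=3$. For $n\ge n_0(b)$ we have
$$
\bigl|\{b^{n-1}\le a<b^n:\ \gcd(a,b)=1,\
\max\{\Omega(a),\Omega(\rev a)\}\le k\}\bigr|\gg_b\frac{b^n}{n^2}.
$$
If $b$ exceeds an effectively computable constant, the same holds with $k=2$.
\end{theorem}

In particular, $8$ may be replaced by $3$ in~\eqref{eq:eight}.

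\subsection{Our approach}

Chen's sieve needs a level of distribution close to $1/2$. We cannot prove this
for reversed primes in any given base. Instead, we assume that
Theorem~\ref{thm:chen} fails and we work in many exceptional bases
$b_1<\dots<b_K$ at once. Let $a_i$ be the reverse of $a$ in base $b_i$.

If the bases increase fast enough, then divisor sums of $a,a_1,\dots,a_K$ are
nearly independent as long as the sum of their levels is less than $1$
(Proposition~\ref{prop:several}). Thus, for a sieve weight $G$ of level almost
$1/2$, we can compute the variance of $\sum_iG(a_i)$. With respect to a weight
of Maynard--Tao type~\cite{May}, this sum is concentrated at its mean. It then
has nearly the same mean over the primes $a$. This replaces the
Bombieri--Vinogradov theorem, on average over $i$, and we conclude with Chen's
weights and his switching principle. Second moments with respect to
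Maynard--Tao weights were used by Banks, Freiberg and Maynard~\cite{BFM}.
Switching with two different levels is studied in~\cite{MZ}.

The independence comes from a positive definite majorant of
$$
F_n(\alpha,\vt)=b^{-n}\sum_{0\le a<b^n}\e(\alpha R_n(a)-\vt a),
$$
which we construct in Section~\ref{sec:F}. The smallest base involved gives a
small power saving, and the larger bases lose much less than this.

For Theorem~\ref{thm:three} we use Selberg's weighted sieve, as developed
in~\cite{HB}, together with a bilinear estimate
(Proposition~\ref{prop:one}). In small bases this estimate relies on the
truncation of carries introduced by Mauduit and Rivat~\cite{MR}.

\section{Study of $F_n(\alpha,\vt)$}\label{sec:F}

\subsection{Product formula and exceptional frequencies}

Let $U_H(x)=|\sin(\pi Hx)/(H\sin\pi x)|$. Summing over the digits gives
$$
|F_n(\alpha,\vt)|=|F_n(\vt,\alpha)|=\prod_{j=0}^{n-1}U_b(x_j),
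\qquad x_j=\alpha b^{n-1-j}-\vt b^j ,
$$
and we have $U_b(x)\le\exp(-c\|x\|^2)$. Put
$$
\cB(\ell,\rho)=\Bigl\{\gamma\in\T:\ \sum_{0\le j<\ell}\|b^j\gamma\|^2\le\rho\ell\Bigr\}.
$$
As in \cite{Col,DMRSS}, we eliminate $\vt$ through the identity
$bx_j-x_{j+1}=(b^2-1)b^{n-2-j}\alpha$. For $0\le u\le n-\ell$ it gives
\begin{equation}\label{eq:elim}
(b^2-1)b^{n-u-\ell}\alpha\notin\cB(\ell,\rho)
\quad\Longrightarrow\quad
\sum_{u\le j<u+\ell}\|x_j\|^2\ge c(\rho\ell-1).
\end{equation}
We call $\alpha$ \emph{$\rho$-bad} if $(b^2-1)\alpha\in\cB(n,\rho)$, and
\emph{$\rho$-good} otherwise.

\begin{lemma}\label{lem:bad}
Let $\eps>0$, and let $\rho$ be small enough in terms of $b$ and $\eps$. For
all $\ell\ge1$:
\begin{itemize}
\item[(i)] $\cB(\ell,\rho)$ is covered by at most $b^{1+\eps\ell}$ intervals of
length $b^{-\ell}$;
\item[(ii)] we have $\sum q^{-1/3}\le\eps$, the sum being over the reduced
fractions $h/q\in\cB(\ell,\rho)$ with $q>1$, $\gcd(q,b)=1$ and
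$4q^2\le b^\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
If the digits of $\gamma$ of ranks $j+1$ and $j+2$ differ, then
$\|b^j\gamma\|\ge b^{-2}$. So the first $\ell$ digits of
$\gamma\in\cB(\ell,\rho)$ contain at most $b^4\rho\ell$ changes. There are at
most $b\sum_{i\le b^4\rho\ell}\binom\ell ib^i$ such strings, which gives (i).

For (ii), consider the fractions with $q\sim Q$, where $4Q^2\le b^\ell$. Let
$s\le\ell$ be least with $b^s\ge4Q^2$. If $\gamma\in\cB(\ell,\rho)$, then
$b^{is}\gamma\in\cB(s,4\rho)$ for at least half of the integers
$0\le i<\lfloor\ell/s\rfloor$. Our fractions are $b^{-s}$-spaced and are
permuted by multiplication by $b$. By (i) with exponent $1/12$, only
$O(Q^{1/6})$ of them lie in $\cB(\ell,\rho)$. Finally $\|b^jh/q\|\ge1/q$, so
only $q\ge\rho^{-1/2}$ occur. The sum is therefore $O(\rho^{1/12})$.
\end{proof}

\subsection{A positive definite majorant}

For $b\ge12$ we put
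$$
\psi=\frac1b\sum_{H=1}^bU_H^2,\qquad
\psi^+(x)=\max_{|y|\le1/b}\psi(x+y),\qquad
b^{\kappa_b}=\max_x\sum_{r=0}^{b-1}\psi^+(x+r/b).
$$
Then $1/b\le\psi\le\psi(0)=1$. The Fourier coefficients of $\psi$ are
non-negative and supported in $(-b,b)$. By induction on $s$,
\begin{equation}\label{eq:L1}
\int_0^1\prod_{0\le j<s}\psi^+(b^jx)\,dx\le b^{(\kappa_b-1)s}.
\end{equation}

\begin{lemma}\label{lem:psi}
We have $\kappa_b\ll\log\log b/\log b$ with an absolute effective constant.
The function $\Psi_n(\alpha,\vt)=\prod_{j<n}\psi(x_j)$ satisfies
$|F_n|\le\Psi_n$. If $\alpha$ or $\vt$ is $\rho$-good, then
\begin{equation}\label{eq:saving}
|F_n(\alpha,\vt)|\ll b^{-cn}\Psi_n(\alpha,\vt),\qquad c=c(b,\rho)>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $0<x\le1/2$. From $\sum_{H\ge1}H^{-2}\sin^2(\pi Hx)=\frac{\pi^2}2x(1-x)$
we get
\begin{equation}\label{eq:psi}
\tfrac{\pi^2}2x(1-x)-\tfrac1b\le b\,\psi(x)\sin^2\pi x\le\tfrac{\pi^2}2x .
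\end{equation}
Hence $\psi(x)\le2/(bx)$ and $b^{\kappa_b}\ll\log b$.

For $x\ge1/b$ the left side of \eqref{eq:psi} exceeds $\sin\pi x$. To see this,
use $\sin\pi x\le\pi x$ if $x\le1/10$, and $\sin\pi x\le4x(1-x)$ otherwise. So
$\psi>U_b$ on $[1/b,1/2]$. For $x<1/b$ and $H\le b$ we have
$$
-\log U_H(x)=\sum_{k\ge1}\frac{\zeta(2k)}k(H^{2k}-1)x^{2k}
\le-\frac{H^2-1}{b^2-1}\log U_b(x).
$$
The inequality of arithmetic and geometric means then gives
$\psi\ge U_b^{(2b+5)/(3b+3)}\ge U_b^{3/4}$ in this range. Altogether
$U_b(x)\le\psi(x)\exp(-c\|x\|^2)$ for all $x$. We conclude by \eqref{eq:elim}
and the symmetry between $\alpha$ and $\vt$.
\end{proof}

\section{Linear and bilinear sums}

From now on $b^n\asymp N$.

\subsection{Dominating measures}

For a finite positive measure $\mu$ on $\T$, put
$\widehat\mu(h)=\int\e(h\alpha)\,d\mu(\alpha)$ and $\|\mu\|=\widehat\mu(0)$.
Let $\delta_\alpha$ be the unit mass at $\alpha$. We say that $\mu$
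\emph{dominates} a function $T$ on $\Z$ if
$T(x)=\int w(\alpha)\e(\alpha x)\,d\mu(\alpha)$ with $|w|\le1$. The
\emph{frequencies} of $T$ are the $\alpha$ with $w(\alpha)\ne0$. If $I$ is an
interval of at most $L$ integers, then
$\sum_{x\in I}\e(\alpha x)\ll\sum_{H=2^j\le L}HU_H(\alpha)^2$, and so
\begin{equation}\label{eq:fejer}
\sum_{x\in I}T(x)\ll\log(2L)\sum_{|h|\le L}|\widehat\mu(h)| .
\end{equation}

\begin{defin}
Let $\sigma$ be a positive measure with $\widehat\sigma\ge0$, and let $D\ge1$.
The class $\cC(\sigma;Y,D)$ consists of the functions dominated by some $\mu$
with
$$
\widehat\mu(h)\la Y\widehat\sigma(h)\quad(0<|h|\le N^2),\qquad
\|\mu\|\la YD\|\sigma\| .
$$
\end{defin}

Products are dominated by convolutions, and $\widehat\sigma\le\|\sigma\|$.
Hence
\begin{equation}\label{eq:product}
T\in\cC(\sigma;Y,D),\quad T'\in\cC(\sigma';Y',D')
\quad\Longrightarrow\quad TT'\in\cC(\sigma;YY'\|\sigma'\|,DD').
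\end{equation}
The indicator function of an arithmetic progression with $O(N)$ terms lies in
$\cC(\delta_0;1,1)$.

By a \emph{kernel} we mean a function $\Psi(\alpha,\vt)\ge0$ of the form
$\E\e(\sum_{j<n}k_jx_j)$, where $(k_j)$ is a random vector of integers with
$|k_j|<b$. Unless we say otherwise, the kernel is $\Psi_n$. We define
$$
R\mu=b^n\Bigl(\int\Psi(\alpha,\vt)\,d\mu(\alpha)\Bigr)d\vt,\qquad
\sigma_b=R\delta_0 .
$$
Writing $P=\sum k_jb^j$ and $P^*=\sum k_jb^{n-1-j}$, we have
\begin{equation}\label{eq:Rmu}
\widehat{R\mu}(h)=b^n\E\bigl(\one_{P=h}\,\widehat\mu(P^*)\bigr).
\end{equation}
Each of $P$ and $P^*$ vanishes only when all the $k_j$ do. Thus
$\|R\mu\|=\|\sigma_b\|\,\|\mu\|$. Moreover $\sum_h\widehat\sigma_b(h)=b^n$, and
for the kernel $\Psi_n$ we have $\|\sigma_b\|\ll N^{\kappa_b}$ by
\eqref{eq:L1}.

Let $T^R(a)=T(R_n(a))$ for $0\le a<b^n$, and $T^R(a)=0$ otherwise. Its Fourier
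transform is
\begin{equation}\label{eq:TR}
\sum_aT^R(a)\e(-\vt a)=b^n\int w(\alpha)F_n(\alpha,\vt)\,d\mu(\alpha).
\end{equation}
Suppose that $|F_n(\alpha,\cdot)|\ll\Delta\Psi(\alpha,\cdot)$ for every
frequency $\alpha$ of $T$. Then \eqref{eq:Rmu} and \eqref{eq:TR} show that
\begin{equation}\label{eq:reverse}
T\in\cC(\sigma;Y,D)\quad\Longrightarrow\quad T^R\in\cC(R\sigma;\Delta Y,D).
\end{equation}

\subsection{Sums of types I and II}

Let $\fM(Z)$ be the set of $\vt\in\T$ within $Z/N$ of a fraction with
denominator at most $Z$. Let $ML\asymp N$ and $1\le Z\le\min(M,L)$. If
$\vt\notin\fM(Z)$, Dirichlet's theorem gives a reduced fraction with
$|\vt-h/q|\le q^{-2}$ and $Z<q\le N/Z$. Hence, in the usual way,
\begin{equation}\label{eq:vin}
\sum_{|m|\le M}\min(L,\|m\vt\|^{-1})\la N/Z\qquad(\vt\notin\fM(Z)).
\end{equation}

\begin{lemma}\label{lem:types}
Let $T\in\cC(\sigma;Y,D)$.
\begin{itemize}
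\item[(i)] Suppose that $\sum_h\widehat\sigma(h)\ll N$ and
$MD\|\sigma\|\ll N$. For any intervals $I_m$ of $O(N/m)$ integers, we have
$\sum_{m\le M}|\sum_{l\in I_m}T(ml)|\la YN$.
\item[(ii)] Suppose that $ML\asymp N$, $D\|\sigma\|\ll L^{1/2}$ and
$\|\sigma\|^2\ll\min(M,L,N^{1/4})$. Let $A\ge1$ be such that
$\sigma(\fM(Z))\la AZ^{1/2}$ for $1\le Z\le N^{1/4}$. If
$|\beta_m|,|\beta'_l|\le1$, then
$$\sum_{m\sim M}\sum_{l\sim L}\beta_m\beta'_l\,T(ml)\la AYN .$$
\end{itemize}
\end{lemma}

\begin{proof}
The function $l\mapsto T(ml)$ is dominated by a measure with transform
$h\mapsto\widehat\mu(mh)$. Part (i) follows from \eqref{eq:fejer} and the
divisor bound.

In (ii), by the Cauchy--Schwarz inequality and \eqref{eq:fejer}, the square of
the sum is
$$
\la L\sum_{|h|\le2L}\Bigl(\sum_{m\sim M}|\widehat\mu(mh)|\Bigr)^2
\la LY^2\bigl(M^2D^2\|\sigma\|^2+\Sigma\bigr),\qquad
\Sigma=\sum_{|h|\le2L}\Bigl(\sum_{m\sim M}\widehat\sigma(mh)\Bigr)^2 .
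$$
Minkowski's inequality gives
$$
\Sigma^{1/2}\le\int\Bigl(\sum_{|h|\le2L}\Bigl|\sum_{m\sim M}\e(\vt mh)\Bigr|^2\Bigr)^{1/2}d\sigma(\vt).
$$
The integrand is always $O(ML^{1/2})$. By \eqref{eq:vin} it is
$\la ML^{1/2}Z^{-1/2}$ outside $\fM(Z)$. A dyadic decomposition in
$Z\le\min(M,L,N^{1/4})$ yields $\Sigma\la A^2M^2L$, and (ii) follows.
\end{proof}

\subsection{The mass of the major arcs}

\begin{lemma}\label{lem:major}
Suppose that $\kappa_b\le1/8$, and let $1\le Z\le N^{1/4}$.
\begin{itemize}
\item[(i)] We have $\sigma_b(\fM(Z))\ll Z^{1/2}$.
\item[(ii)] Let $\eps>0$, let $B\ge B_0(b,\eps)$ be a second base, and let
$R_B$ be the operator $R$ in base $B$. Then
$(R_B\sigma_b)(\fM(Z))\ll N^\eps Z^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_b$ and $\Pi_{U,V}(\vt)=\prod_{U\le b^j<V}\psi(b^j\vt)$ for
$1\le U\le V$. The density of $\sigma_b$ is $O(N\Pi_{1,N})$. The following facts
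hold with constants that depend only on $b$.
\begin{itemize}
\item[(a)] If $|\vt-\vt'|\le1/V$, then $\Pi_{U,V}(\vt)\asymp\Pi_{U,V}(\vt')$.
\item[(b)] The sum of $\Pi_{U,V}$ over $1/V$-spaced points of an interval of
length $1/U$ is $O((V/U)^\kappa)$.
\end{itemize}
Indeed (a) holds because $\log\psi$ is Lipschitz, and (b) follows from (a) and
\eqref{eq:L1}.

The arcs of $\fM(Z)$ have $Z^{-2}$-spaced centres, and
$\Pi_{1,N}\le\Pi_{1,Z^2}\Pi_{N/Z,N}$. So (a) and (b) give
$\sigma_b(\fM(Z))\ll Z^{3\kappa}$, which proves (i).

For (ii), let $n$ now be the length in base $B$, so that $B^n\asymp N$. If
$\alpha=0.d_1d_2\ldots$ in base $B$, put $\alpha^*=0.d_n\ldots d_1$. Then
$\|B^{n-1-j}\alpha-B^j\alpha^*\|\le1/B$ for $0\le j<n$. Hence the kernel of base
$B$ at the point $(\alpha^*+x,\alpha)$ is at most $\prod_{j<n}\psi_B^+(B^jx)$,
where $\psi_B^+$ is the function $\psi^+$ of base $B$. By \eqref{eq:L1},
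$$
(R_B\sigma_b)(\fM(Z))\ll N^{\kappa_B}\sup_{x,\beta}
\sum_{h/q}\ \sum_{u\ll Z}\Pi_{1,B^n}\bigl(x+(h/q+uB^{-n}+\beta)^*\bigr),
$$
where $h/q$ runs over reduced fractions with $q\le Z$, and $u$ over integers. We
may fix the largest divisor $q_0$ of $q$ composed of primes dividing $B$, since
it takes $\la1$ values.

Let $H_j=\{\gamma\in q_0^{-1}\Z/\Z:\ B^j\gamma=0\}$. We claim that for all
$\alpha$, $x$ and $0\le j\le n$,
\begin{equation}\label{eq:tree}
\sum_{\gamma\in H_j}\Pi_{B^{n-j},B^n}\bigl(x+(\alpha+\gamma)^*\bigr)\le C^j|H_j|^\kappa,
\end{equation}
where $C$ depends only on $b$. This is trivial for $j=0$. Let $j\ge1$,
$U=B^{n-j}$ and $s=|H_j/H_{j-1}|$. Adding an element of $H_j$ to $\alpha$
changes only $d_1,\dots,d_j$. The digit $d_j$ is constant on each coset of
$H_{j-1}$, and on the $s$ cosets it runs through a progression of difference
$B/s$. So the truncations of $(\alpha+\gamma)^*$ to $n-j+1$ digits are $s$
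points, one for each coset, which are $1/(sU)$-spaced in an interval of length
$1/U$. We have $\Pi_{U,B^n}\le\Pi_{U,sU}\Pi_{BU,B^n}$. We apply (a) and (b) to
the first factor, and the induction hypothesis on each coset to the second. This
proves \eqref{eq:tree}.

Choose $\ell\le n$ such that $B^\ell/Z^3$ is sufficiently large but bounded.
Take two of the points $h/q+uB^{-n}+\beta$. Either they have the same $u$ and
differ by an element of $H_{n-\ell}$, or their multiples by $B^{n-\ell}$ are at
least $B^{-\ell}$ apart in $\T$. In the second case their images under $*$ have
different strings of first $\ell$ digits. We write
$\Pi_{1,B^n}=\Pi_{1,B^\ell}\Pi_{B^\ell,B^n}$ and use (a), (b) and
\eqref{eq:tree} with $j=n-\ell$. The sum is
$\ll B^{\ell\kappa}C^nq_0^\kappa\ll C^nZ^{4\kappa}$. This proves (ii) as soon as
$\kappa_B+\log C/\log B<\eps$.
\end{proof}

\section{Sieve functions}

We use Selberg's sieve in its Fourier form; compare~\cite{RR}. Let $W$ be a
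fixed multiple of $6$ and put $\cL=\frac{\varphi(W)}W\log N$. In this section
$q$ is squarefree and coprime to $W$. We recall that
\begin{equation}\label{eq:sumphi}
\sum_{q\le X}\frac1{\varphi(q)}=\frac{\varphi(W)}W\log X+O(1)\qquad(X\ge1).
\end{equation}
Put $u_p(x)=-1$ if $p\mid x$, and $u_p(x)=1/(p-1)$ otherwise. Let
$u_q=\prod_{p\mid q}u_p$. Up to sign, $\varphi(q)u_q$ is the Ramanujan sum of
modulus $q$.

\begin{defin}
A \emph{sieve function} for $W$, of level $D\le N$ and with constant $C$, is a
function $f=\sum_{q\le D}c_qu_q$ with real coefficients
$|c_q|\le C3^{\omega(q)}$. Its \emph{mean} is $\mean f=c_1$. The constant $C$ is
always independent of $N$.
\end{defin}

Such a function has the form $\sum_{d\mid x,\,d\le D}\lambda_d$ with
$\lambda_d\la1$. Its Fourier coefficient at a reduced fraction $h/q$ is
$\pm c_q/\varphi(q)$. So every partial sum of its Fourier expansion is dominated
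by
$$
\mu_D=C\sum_{q\le D}\frac{3^{\omega(q)}}{\varphi(q)}\sum_{h\bmod q}\delta_{h/q}.
$$
We have $\|\mu_D\|\la D$, and $\widehat\mu_D(h)\la1$ for $0<|h|\le N^2$. These
partial sums therefore lie in $\cC(\delta_0;1,D)$.

For a set $\cQ$, put $\Lambda_\cQ=\sum_{q\in\cQ}u_q$ and
$S(\cQ)=\sum_{q\in\cQ}1/\varphi(q)$. Let $\omega_z(x)$ be the number of primes
$p<z$ with $p\mid x$ and $p\nmid W$.

\begin{lemma}\label{lem:selberg}
Let $X,z\ge1$ and $X^2z\le N$.
\begin{itemize}
\item[(i)] If $-2\le\lambda_q\le2$, then
$\cL^{-1}(\sum_{q\le X}\lambda_qu_q)^2$ is a sieve function of level $X^2$ and
mean $\cL^{-1}\sum_q\lambda_q^2/\varphi(q)$.
\item[(ii)] Let $\cQ$ consist of all $q\le X$, or of those with all prime
factors less than $z$. Put $\cQ_p=\{q\in\cQ:\ p\nmid q,\ q>X/p\}$. Then
$\cL^{-1}\omega_z\Lambda_\cQ^2$ is a sieve function of level $X^2z$ and mean
$\cL^{-1}\sum_{p<z,\,p\nmid W}S(\cQ_p)/p$.
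\end{itemize}
The constants depend only on $W$.
\end{lemma}

\begin{proof}
We have $u_p^2=\frac1{p-1}-\frac{p-2}{p-1}u_p$. Hence the coefficient of $u_q$
in $(\sum\lambda_ru_r)^2$ is at most
$$
\sum_{\operatorname{lcm}(q_1,q_2)=q}\ \sum_r\frac{|\lambda_{q_1r}\lambda_{q_2r}|}{\varphi(r)}
$$
in modulus, with equality for $q=1$. This gives (i). It also shows that the
coefficients of $\Lambda_{\cQ_p}^2$ are $O(3^{\omega(q)}\log p)$. If $p<z$,
$p\nmid W$ and $p\mid x$, then $u_{pq}(x)=-u_q(x)$ for $p\nmid q$, so that
\begin{equation}\label{eq:Qp}
\Lambda_\cQ(x)=\Lambda_{\cQ_p}(x).
\end{equation}
Since $\one_{p\mid x}=\frac1p-\frac{p-1}pu_p(x)$, the coefficient of $u_q$ in
$\omega_z\Lambda_\cQ^2$ is
$\ll3^{\omega(q)}(\sum_{p<z}\frac{\log p}p+\sum_{p\mid q}\log p)$. This gives
(ii).
\end{proof}

When $\cQ$ consists of all $q\le X$, the identity \eqref{eq:Qp} holds without
the restriction $p<z$. We next record a form of the fundamental lemma.

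\begin{lemma}\label{lem:fund}
Let $\eta>0$ be small and $z_0=N^{\eta^2}$. Let $0\le h_d\le1$ be supported on
squarefree $d\le N^{1/2-6\eta}$ with no prime factor less than $z_0$. Put
$$
G(x)=\one_{P^-(x)\ge z_0}\sum_{d\mid x}h_d,\qquad
m(G)=e^{-\gamma_0}\eta^{-2}\sum_d\frac{h_d}d .
$$
There are sieve functions $G^\pm$ of level $N^{1/2-3\eta}$, with constants
depending only on $W$ and $\eta$, such that $G^+\ge\max(0,G^-)$ everywhere and
$G^-\le\cL G\le G^+$ on the positive integers coprime to $W$. For large $N$ we
have, with absolute constants,
$$m(G)\ll\eta^{-4},\qquad \mean{G^\pm}=m(G)+O(\eta^{10}).$$
\end{lemma}

\begin{proof}
Let $\cQ$ be the set of $q\le N^\eta$ with all prime factors less than $z_0$.
Take
$$
G^+(x)=\cL\,\frac{\Lambda_\cQ(x)^2}{S(\cQ)^2}\sum_{d\mid x}h_d,\qquad
G^-=(1-\omega_{z_0})G^+ .
$$
The inequalities are clear. The expansion of $\sum_{d\mid x}h_d$ in the $u_q$
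involves only primes $p\ge z_0$. It has mean $\sum h_d/d$, and its coefficients
are at most $\prod_{z_0\le p\le N}(1+1/p)\ll\eta^{-2}$ in modulus. So $G^\pm$
are sieve functions by Lemma~\ref{lem:selberg}.

Let $S_0=\prod_{p<z_0,\,p\nmid W}\frac p{p-1}=(e^{\gamma_0}\eta^2+o(1))\cL$.
Rankin's trick with exponent $1/\log z_0$ shows that $S_0-S(\cQ)$ and
$S(\cQ_p)$ are $O(e^{-1/\eta}S_0)$. By \eqref{eq:sumphi} we also have
$S(\cQ_p)\ll S_0\log p/\log z_0+O_W(1)$. Taking the geometric mean of these two
bounds gives $\sum_{p<z_0}S(\cQ_p)/p\ll e^{-1/(2\eta)}S_0$ for large $N$. Thus
$\mean{G^\pm}=m(G)(1+O(e^{-1/(2\eta)}))$.
\end{proof}

\section{Estimates in one base}\label{sec:one}

In this section $N=b^n$, $W=b^3-b$ and
$$
\cA=\{b^{n-1}\le a<2b^{n-1}:\ a\equiv1\bmod b,\ \gcd(a,b^2-1)=1\}.
$$
Since $\rev a\equiv b^{n-1}a\bmod(b^2-1)$, reversal permutes $\cA$.

\begin{prop}\label{prop:one}
Let $0<\eta\le1/100$ and $\eps>0$. Let $\xi=1/2$; if $b\ge12$ and
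$\kappa_b\le\eta/2$, we may also take $\xi=1$. Let $f$ be a sieve function of
level $D\le N^{\xi/2-\eta}$. For large $n$ there is a real function $g$ with
$|f-\mean f-g|\le\eps$ and the following properties. If $MD\le N^{\xi-\eta}$,
then
\begin{equation}\label{eq:I}
\sum_{m\le M}\Bigl|\sum_{a\in\cA,\ m\mid a}g(\rev a)\Bigr|\ll N^{1-c}.
\end{equation}
If $N^\eta\le M\le N^{1/2}$, $MD^2\le N^{\xi-\eta}$ and
$|\beta_m|,|\beta'_l|\le1$, then
\begin{equation}\label{eq:II}
\sum_{m\sim M}\ \sum_{l:\ ml\in\cA}\beta_m\beta'_l\,g(\rev{ml})\ll N^{1-c}.
\end{equation}
\end{prop}

For $\xi=1/2$ we need a lemma on carries.

\begin{lemma}\label{lem:carry}
Let $\rho>0$. There are $0<c_0<1$ and, for each $\ell$, a set of
$O(b^{(1-c_0)\ell})$ exceptional residues modulo $b^\ell$, with the following
property. If $d$ is not exceptional and $(b^2-1)\gamma\notin\cB(\ell,\rho)$,
then for all real $\beta$ and $\vt$,
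$$
\sum_{0\le x<b^\ell}\e\bigl(\beta R_\ell(x)+\vt x-\gamma R_\ell(x+d)\bigr)\ll b^{(1-c_0)\ell}.
$$
\end{lemma}

\begin{proof}
Call $j\le\ell-4$ \emph{marked} if $4\mid j$ and the digits of $d$ in positions
$j,\dots,j+3$ are $0,1,0,0$. Choose $x$ at random. Call a marked $j$
\emph{active} if the digits of $x$ in these positions are
$0$, $b-2+y$, $b-2+y'$, $0$, with $y,y'\in\{0,1\}$. These events are
independent and have probability $4b^{-4}$.

For an active $j$, the digits of $x+d$ in positions $j+1$, $j+2$, $j+3$ are
$$(b-1)(1-y),\qquad b-2+y+y'-byy',\qquad yy',$$
and its other digits do not depend on $y,y'$. So the phase is an affine function
of $(y,y')$ plus $\gamma_jyy'$, where $\gamma_j=(b^2-1)b^{\ell-4-j}\gamma$. The
average over $y,y'$ has modulus at most
$$
\max_t\tfrac12\bigl(|\cos\pi t|+|\cos\pi(t+\gamma_j)|\bigr)\le1-\tfrac12\|\gamma_j\|^2 .
$$
We condition on the set of active positions and on all the remaining digits.
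This bounds the sum by
$b^\ell\exp(-2b^{-4}\sum_{j\text{ marked}}\|\gamma_j\|^2)$.

Fix $S$ with $(1-b^{-4})^S\le\rho/2$, and cut the positions into consecutive
blocks of length $4S$. Call $d$ exceptional if more than a proportion $\rho$ of
the complete blocks have no marked position. By Hoeffding's inequality there are
$O(b^{(1-c)\ell})$ such $d$. For any other $d$, all but $\rho\ell+O(1)$ of the
integers $0\le i<\ell$ admit a marked $j$ with $i-8S\le\ell-4-j\le i$. For these
$i$ we have $\|b^i(b^2-1)\gamma\|\le b^{8S}\|\gamma_j\|$. As
$\|\cdot\|^2\le1/4$, it follows that
$\sum_{j\text{ marked}}\|\gamma_j\|^2\gg\ell$ for large $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Suppose first that $\xi=1$. Let $g$ be the part of the Fourier expansion of $f$
with $\rho$-good frequencies. For small $\rho$, Lemma~\ref{lem:bad}(ii) gives
$|f-\mean f-g|\le\eps$. By \eqref{eq:saving}, \eqref{eq:reverse} and
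\eqref{eq:product} we have $\one_\cA g^R\in\cC(\sigma_b;N^{-c},D)$. Both
estimates now follow from Lemmas~\ref{lem:types} and~\ref{lem:major}(i). From
now on $\xi=1/2$.

\emph{Step 1: choice of $g$.} Put $u=\lfloor n/2\rfloor$ and
$\ell=\lfloor\eta n/10\rfloor$, and let $\rho$ be small. Call $\alpha$
\emph{singular} if $(b^2-1)b^{n-u-\ell}\alpha\in\cB(\ell,\rho)$. We obtain $g$
from $f$ by deleting the singular frequencies with denominator at most
$b^{\ell/3}$, including $0$. Lemma~\ref{lem:bad}(ii) gives
$|f-\mean f-g|\le\eps$.

By Lemma~\ref{lem:bad}(i), there are $O(b^{\ell/10}(1+Q^2b^{-\ell}))$ singular
frequencies with denominator $q\sim Q$. By the large sieve, the singular part of
$g$ therefore has mean square $O(N^{-c})$ on $[0,N)$. By the Cauchy--Schwarz
inequality and the divisor bound, it contributes $O(N^{1-c})$ to \eqref{eq:I}
and \eqref{eq:II}. In proving these bounds we may thus assume that $g$ has no
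singular frequency.

\emph{Step 2: proof of \eqref{eq:I}.} We use the kernel
$$\Psi=\frac12\prod_{j<u}U_b(x_j)^2+\frac12\prod_{j\ge u+\ell}U_b(x_j)^2,$$
for which $\|R\delta_0\|\ll N^{1/2}b^\ell$. By \eqref{eq:elim} we have
$|F_n|\ll N^{-c}\Psi$ when $\alpha$ is not singular. So \eqref{eq:I} follows
from \eqref{eq:reverse} and Lemma~\ref{lem:types}(i).

\emph{Step 3: reduction of \eqref{eq:II}.} Let $b^{w-1}\le2M<b^w$, so that
$w\ge3\ell$. Let $T(a)=g(R_n(a))$ for all $a\ge0$. We remove the condition
$ml\in\cA$ by splitting into classes modulo $W$ and using Perron's formula. It
is then enough to bound
$$
\Sigma=\sum_{m\sim M,\ \gcd(m,b)=1}\ \sum_{0\le l<b^{n-w+2}}\beta_m\beta'_l\,T(ml).
$$
We split the range of $m$ into intervals of length $b^{2\ell}$ and classes
modulo $b^\ell$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|\Sigma|^2\ll Nb^{-\ell}\sum_{|v|<b^\ell}\sum_m\Bigl|\sum_lT(ml)\overline{T(m'l)}\Bigr|,
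\qquad m'=m+b^\ell v,
\end{equation}
where $m,m'\sim M$. Since $g^4\in\cC(\delta_0;1,D^4)$ and $MD^4\le N$, the bound
\eqref{eq:fejer} gives $\sum_{m,l}|T(ml)|^4\la N$. By H\"older's inequality we
may therefore discard any set of $O(b^\ell N^{1-c})$ triples $(v,m,l)$.

Put $r=\lfloor c_0\ell\rfloor$ and $k=u-w-r$. We cut the digits of $l$ as
$$
l=l_1+b^ks+b^{k+\ell}y+b^ut+b^{u+\ell}l_2,\qquad
l_1<b^k,\quad s,t<b^\ell,\quad y<b^{w+r-\ell}.
$$
Each of $l_1$ and $l_2$ takes $\gg N^{1/2}/(Mb^\ell)\ge D^2$ values. We keep
only the triples that satisfy the following conditions.
\begin{itemize}
\item[(1)] $v\ne0$, and no integer within distance $2$ of
$d_0=b^\ell vy/b^{w+r-\ell}$ is exceptional in Lemma~\ref{lem:carry}.
\item[(2)] The fractional part of $m(b^ks+b^{k+\ell}y)/b^u$ is less than
$1-b^{-r}$, and likewise for $m'$.
\item[(3)] The fractional part of $m(b^{k+\ell}y+b^ut)/b^{u+\ell}$ is less than
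$1-b^{-r}$, and likewise for $m'$.
\end{itemize}
For $v\ne0$ and varying $y$, the number $d_0$ is uniformly distributed modulo
$b^\ell$ on a grid of mesh at most $1$. So (1) fails for a proportion
$O(N^{-c})$ of the triples. If (2) or (3) fails for $m$, then $\|ml/b^u\|$ or
$\|ml/b^{u+\ell}\|$ is at most $b^{-r}$. By the divisor bound this also happens
for a proportion $O(N^{-c})$. The same holds for $m'$.

\emph{Step 4: the remaining triples.} Fix $v,m,y$, and put
$z(s)=\lfloor m(b^ks+b^{k+\ell}y)/b^u\rfloor$. By (2) and (3), the digits of
$ml$ fall into three groups:
\begin{itemize}
\item those in positions below $u$ depend only on $(l_1,s)$;
\item those in positions $u,\dots,u+\ell-1$ are the digits of
$z(s)+mt\bmod b^\ell$;
\item the higher ones are the digits of
$\lfloor m(b^{k+\ell}y+b^ut)/b^{u+\ell}\rfloor+ml_2$.
\end{itemize}
The same holds for $m'l$. Its middle group is $z(s)+mt+d(s)\bmod b^\ell$, where
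$d(s)$ is an integer with $|d(s)-d_0|<2$.

Let $\alpha,\alpha'$ be frequencies of $g$. The average over $l_1,s,t,l_2$ of
$\e(\alpha R_n(ml)-\alpha'R_n(m'l))$, multiplied by the indicators of (2) and
(3), is
\begin{equation}\label{eq:factor}
\E_{s,t}\ \Phi_1(s)\,\Phi_2(t)\,\Xi_{d(s)}(z(s)+mt).
\end{equation}
Here $\Phi_1$ is the average over $l_1$ of the factor coming from the first
group, $\Phi_2$ is the average over $l_2$ of the factor coming from the third
group (each includes its indicator), and
$$
\Xi_d(x)=\e\bigl(b^{n-u-\ell}(\alpha R_\ell(x)-\alpha'R_\ell(x+d))\bigr).
$$
We split according to the $O(1)$ values of $d(s)$. By Lemma~\ref{lem:carry}, the
normalized Fourier coefficients of $\Xi_d$ modulo $b^\ell$ are
$O(b^{-c_0\ell})$. Modulo $b^\ell$, the map $t\mapsto mt$ is a bijection and
$z(s)$ takes each value $O(b^r)$ times. By Parseval's identity,
\eqref{eq:factor} is
$$
\ll b^{r/2-c_0\ell}\bigl(\E_s|\Phi_1(s)|^2+\E_t|\Phi_2(t)|^2\bigr).
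$$

We now integrate over $\alpha$ and $\alpha'$ against $\mu_D$. Opening the square
bounds $\iint|\Phi_i|^2d\mu_Dd\mu_D$ by an average of
$\widehat\mu_D(h)\widehat\mu_D(h')$ over pairs $l_i,l_i'$. Here $h$ and $h'$ are
the resulting differences in the contribution of the relevant group to $R_n(ml)$
and $R_n(m'l)$. For each $l_i$, we have $hh'=0$ for only $O(1)$ values of
$l_i'$. Since $l_i$ takes $\gg D^2$ values, the average is $\la1$. Hence
\eqref{eq:CS} is $O(N^{2-c})$.
\end{proof}

\section{Estimates in several bases}

\subsection{Products of three primes}

We use Gallagher's prime number theorem \cite[Theorem~7]{Gal} in the following
form; see \cite[Lemma~4.3]{MV}.

\begin{lemma}\label{lem:gal}
There is an absolute $c>0$ with the following property. Let
$\exp(\sqrt{\log X})\le P\le X^c$, and let $J\subset[1,X]$ be an interval of
length $|J|\ge X/P$. Then
$$
\Bigl|\sum_{p\in J}\log p-|J|\Bigr|+\sum_\chi\Bigl|\sum_{p\in J}\chi(p)\log p\Bigr|
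\ll|J|\exp\Bigl(-c\frac{\log X}{\log P}\Bigr).
$$
Here $\chi$ runs over the primitive characters with conductor in $(1,P]$, with
at most one exception. The exception, if there is one, is a real character whose
$L$-function has a real zero $1-O(1/\log P)$. The implied constants are
absolute.
\end{lemma}

Let $W=b^3-b$ and $0<\eta\le1/100$. Let $\mathbf t=(t_1,t_2)$ with
$1/10\le t_1\le0.35$, $t_2\ge1/3$ and $t_1+t_2\le0.7$. With $p_1,p_2$ restricted
by $N^{t_i}\le p_i<N^{t_i+\eta}$, put
$$
E_{\mathbf t}(x)=\one_{N/3\le x\le3N}\,\frac{\varphi(W)}W\sum_{p_1p_2p_3=x}\log p_3,
\qquad\mean{E_{\mathbf t}}=\sum_{p_1,p_2}\frac1{p_1p_2}.
$$
We write $E=E_{\mathbf t}$ and $\widetilde E(\alpha)=\sum_xE(x)\e(-\alpha x)$.

\begin{lemma}\label{lem:E}
Let $\eps>0$, let $\rho$ be small in terms of $b$ and $\eps$, and let $N$ be
large. There is a function $w\ll1$, supported on the $\rho$-good points, such
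that for all $x\in[N/2,2N]$ coprime to $W$,
$$
E(x)\le\mean E+\eps+\operatorname{Re}\int_\T w(\alpha)\widetilde E(\alpha)\e(\alpha x)\,d\alpha .
$$
\end{lemma}

\begin{proof}
We choose $\upsilon>0$ small in terms of $b$ and $\eps$, and then $\rho$ small.
Put
$$
Z=N^\upsilon,\qquad \ell=\lceil\log Z/\log2\rceil,\qquad Q=(b^2-1)b^\ell,\qquad
V=\lfloor N/(QZ^2)\rfloor .
$$
Note that $Q=N^{O(\upsilon)}$. Let $\Gamma$ be the set of fractions in
$\cB(\lfloor n/2\rfloor,5\rho)$ whose denominator is at most $Z$ and coprime to
$b$. Define
$$
\mathcal K(\alpha)=\sum_{\gamma\in\Gamma}\frac1V\sum_{v=1}^V\e\bigl((Q\alpha-\gamma)v\bigr).
$$
The set $\Gamma$ is $Z^{-2}$-spaced. So all $\gamma$ but the nearest to
$Q\alpha$ contribute $O(Z^4/V)$ in total, and $\mathcal K\ll1$. We take
$w=1-\mathcal K$ on the good points.

Suppose that $\alpha$ is bad and $|\alpha-h/q|\le Z/N$ with $q\le Z$. The
denominator of $\gamma=Qh/q$ is coprime to $b$, and
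$b^j\gamma=(b^2-1)b^{j+\ell}\alpha+O(N^{-1/4})$ for $j<n/2$. Hence
$\gamma\in\Gamma$ and $\mathcal K(\alpha)=1+O(1/Z)$. Outside $\fM(Z)$, the
Cauchy--Schwarz inequality and \eqref{eq:vin}, with $m=p_1$, give
$\widetilde E\la NZ^{-1/2}$. So $(1-\mathcal K)\widetilde E\la NZ^{-1/2}$ at
every bad point. The bad set has measure $O(Z^{1/4}/N)$ by
Lemma~\ref{lem:bad}(i). Fourier inversion now gives
\begin{equation}\label{eq:E}
E(x)=\sum_{\gamma\in\Gamma}\frac1V\sum_{v=1}^VE(x+Qv)\e(-\gamma v)
+\int_\T w\widetilde E\e(\alpha x)\,d\alpha+o(1).
\end{equation}

In the sum over $v$ we fix $p_1,p_2$. Then $p_3$ runs over a reduced class
modulo $Q$, in an interval of length $QV/(p_1p_2)$. We apply
Lemma~\ref{lem:gal} with $X=3N/(p_1p_2)\ge N^{1/4}$ and $P=QZ^3$. A real
primitive character whose conductor divides $Q$ has bounded conductor, so it is
not the exception when $N$ is large. Since $\varphi(Q)/Q=\varphi(W)/W$, the term
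$\gamma=0$ is $\mean E(1+O(e^{-c/\upsilon}))$.

Now let $\gamma=h/q$ be reduced, with $q>1$, and put $r=q(b^2-1)$. The weight
given to $y=p_1p_2p_3$ is $\one_{y\equiv x\bmod Q}\e(-\gamma(y-x)/Q)$. This is
the product of $\one_{y\equiv x\bmod b^\ell}$ and an average of functions
$\e(k(y-x)/r)$ with $\gcd(k,q)=1$. Any Gauss sum
$\sum_{y\bmod r}\chi(y)\e(ky/r)$ has modulus at most $(r\gcd(k,r))^{1/2}$. So, on
reduced classes, the weight is a combination of the Dirichlet characters modulo
$qQ$ with coefficients $O(q^{-1/3}/Q)$. We use Lemma~\ref{lem:gal}, bounding the
principal and exceptional characters by $O(|J|)$. The term $\gamma$ is then
$O(q^{-1/3})$, with a constant depending only on $b$. By
Lemma~\ref{lem:bad}(ii), the sum over $\Gamma$ in \eqref{eq:E} is within
$\eps/2$ of $\mean E$.
\end{proof}

\subsection{Independence of the reverses}

Given bases $b_1,\dots,b_K$, put $W_k=b_k^3-b_k$ and $W_0=W_1\cdots W_K$. We
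call $N$ \emph{admissible} if there are integers $n_k$ with
$[N,3N/2]\subset[b_k^{n_k-1},2b_k^{n_k-1})$ for all $k$. Admissible $N$ can be
arbitrarily large. Indeed, by Dirichlet's theorem there are arbitrarily large
$t$ within $1/10$ of a multiple of every $\log b_k$, and we can take
$N=e^{t+1/10}$.

In this subsection and in Section~\ref{sec:chen}, $\E$ is the average over
$$\cA'=\{N\le a\le3N/2:\ a\equiv1\bmod W_0\}.$$
For $a\in\cA'$, let $a_0=a$ and let $a_k$ be the reverse of $a$ in base $b_k$.
Then $a_k\in[N/2,2N]$ and $\gcd(a_k,W_k)=1$. Put
$\varpi(a)=\frac{\varphi(W_0)}{W_0}\log a$ if $a$ is prime, and $\varpi(a)=0$
otherwise. Thus $\E\varpi=1+o(1)$.

\begin{prop}\label{prop:several}
Let $K\ge1$, $0<\eta\le1/100$, $\eps>0$ and a function $b\mapsto C(b)$ be given.
Every infinite set of bases contains $b_1<\dots<b_K$ with the following
property.

Let $N$ be large and admissible. For $0\le k\le K$, let $f_k\ge0$ be a sieve
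function for $W_k$, of level $D_k\le N^{1/2-\eta}$ and mean at most $\eta^{-5}$.
Assume that $f_k$ has constant $C(b_k)$ for $k\ge1$.
\begin{itemize}
\item[(a)] If $D_0D_1\cdots D_K\le N^{1-\eta}$, then
$\bigl|\E\prod_{k\ge0}f_k(a_k)-\prod_{k\ge0}\mean{f_k}\bigr|\le\eps$.
\item[(b)] If $D_1\cdots D_K\le N^{1/7}$, then
$\bigl|\E\varpi(a)\prod_{k\ge1}f_k(a_k)-\prod_{k\ge1}\mean{f_k}\bigr|\le\eps$.
\item[(c)] Let $i\ge1$ and let $E=E_{\mathbf t}$ be defined in base $b_i$. If
$\prod_{k\ne i}D_k\le N^{(1-t_1)/2-\eta}$, then
$\E E(a_i)\prod_{k\ne i}f_k(a_k)\le\mean E\prod_{k\ne i}\mean{f_k}+\eps$. These
products include $k=0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\eps'$ be small in terms of $K$, $\eta$ and $\eps$. We use only bases with
$\kappa_b\le\eta/10$, and we choose them one at a time.

Suppose that $b_k$ has been chosen. Let $g_k$ be the part of $f_k$ with
$\rho_k$-good frequencies, and put $f_k^+=\mean{f_k}+\eps'+g_k$. By
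Lemma~\ref{lem:bad}(ii) we can take $\rho_k$, depending only on $b_k$, $C(b_k)$
and $\eps'$, so small that
\begin{equation}\label{eq:sandwich}
f_k^+-2\eps'\le f_k\le f_k^+ .
\end{equation}
We also require that Lemma~\ref{lem:E} holds with $\rho_k$ and $\eps'$. Let
$c_k=c(b_k,\rho_k)$ be the exponent in \eqref{eq:saving}. All later bases $B$
are required to satisfy $\kappa_B\le c_k/(4K)$ and $B\ge B_0(b_k,c_k/4)$, with
$B_0$ as in Lemma~\ref{lem:major}.

Regard $g_k(a_k)$ as a function of $a$, extended by zero outside $\cA'$. By
\eqref{eq:saving} and \eqref{eq:reverse}, it lies in
$\cC(\sigma_{b_k};N^{-c_k},D_k)$. Let $S\subset\{1,\dots,K\}$ be non-empty, with
least element $k$. Then \eqref{eq:product} gives
\begin{equation}\label{eq:TS}
T_S(a):=\one_{\cA'}(a)\prod_{j\in S}g_j(a_j)\in
\cC\Bigl(\sigma_{b_k};N^{-3c_k/4},\prod_{j\in S}D_j\Bigr).
\end{equation}

\emph{Parts (a) and (b).} Under the hypothesis of (a), Lemma~\ref{lem:types}(i)
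gives $\E f_0T_S=o(1)$. Under that of (b), we have $\E\varpi T_S=o(1)$. Indeed,
Vaughan's identity \cite[Chapter~13]{IK} reduces this to sums of type I with
$M\le N^{2/3}$ and sums of type II with $M,L\gg N^{1/3}$. These are covered by
Lemmas~\ref{lem:types} and~\ref{lem:major}(i). With products over $k\ge1$, the
inequalities \eqref{eq:sandwich} give
$$
\prod_kf_k^+(a_k)-2\eps'\sum_j\prod_{k\ne j}f_k^+(a_k)\le\prod_kf_k(a_k)\le\prod_kf_k^+(a_k).
$$
We multiply by $f_0$ or by $\varpi$, and expand the outer products in terms of
the $T_S$. Since $\E f_0=\mean{f_0}+o(1)$, this proves (a) and (b).

\emph{Part (c).} Put $D=\prod_{k\ne i}D_k$. Below, $R$ refers to base $b_i$. We
view $E$ as a bilinear form in $m=p_1$ and $l=p_2p_3$, cut off to an interval.
In each dyadic range we have $M\gg N^{1/10}$ and $L\gg N^{1-t_1-\eta}$. The size
conditions of Lemma~\ref{lem:types}(ii) therefore hold whenever
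$\|\sigma\|\ll N^{\eta/5}$.

Replace $f_k$ by $f_k^+$ for all $k\ne0,i$, and expand the product over
$1\le k<i$. A term containing some $g_k$ with $k<i$ is a combination of sums
$$\sum_af_0(a)T_S(a)E(a_i)=\sum_xE(x)\,(f_0T_S)^R(x),$$
where $i\notin S$ and $k=\min S<i$. By \eqref{eq:TS}, \eqref{eq:product} and
\eqref{eq:reverse}, we have $(f_0T_S)^R\in\cC(R\sigma_{b_k};N^{-3c_k/4},D)$.
Lemma~\ref{lem:major}(ii) allows $A=N^{c_k/4}$ in Lemma~\ref{lem:types}(ii), so
these sums are $o(N)$.

The remaining term is $\prod_{1\le k<i}(\mean{f_k}+\eps')$ times
$\sum_xE(x)T^R(x)$, where
$$
T(a)=\one_{\cA'}(a)f_0(a)\prod_{k>i}f_k^+(a_k)\in\cC(\delta_0;N^{c_i/4},D).
$$
As $T\ge0$, Lemma~\ref{lem:E} and Parseval's identity give
$$
\sum_xE(x)T^R(x)\le(\mean E+\eps')\sum_aT(a)+\Bigl|\sum_xE(x)T'(x)\Bigr| .
$$
Here $T'$ is obtained by multiplying the Fourier transform \eqref{eq:TR} of
$T^R$ by the conjugate of the function $w$ of Lemma~\ref{lem:E}. That function
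is supported on good points. So \eqref{eq:saving}, now used in the variable
$\vt$, shows that $T'\in\cC(\sigma_{b_i};N^{-3c_i/4},D)$. The last sum is
$o(N)$ by Lemmas~\ref{lem:types}(ii) and~\ref{lem:major}(i). Finally, as in (a),
$\E T=\mean{f_0}\prod_{k>i}(\mean{f_k}+\eps')+o(1)$. This proves (c).
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem~\ref{thm:chen}}\label{sec:chen}

Call a base exceptional if only finitely many primes satisfy
$\Omega(\rev p)\le2$ in that base. Suppose that there are infinitely many
exceptional bases. We choose, in this order, a small $\eta$, a large $J$, a
large $K$, a small $\eps$, exceptional bases $b_1,\dots,b_K$ given by
Proposition~\ref{prop:several}, and a large admissible $N$. The sieve functions
used below in a base $b$ have constants depending only on $b,\eta,J,K$, and this
defines $C(b)$. In this subsection, implied constants are absolute unless
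indicated. We put $\cL_k=\frac{\varphi(W_k)}{W_k}\log N$ and $z_0=N^{\eta^2}$.

\emph{Step 1: the weights.} For $1\le j\le J$ let $w_j>0$ be proportional to
$1/j$, with $\sum w_j^2=1$. Both $s_1=\sum w_j$ and $s_2=\sum jw_j^2$ are
$\asymp\log J$. Put
$$
\tau=\frac\eta{4Ks_2},\qquad\lambda=K\tau s_1^2\asymp\eta\log J .
$$
Let $\mathcal J$ be the set of $(j_1,\dots,j_K)\in\{1,\dots,J\}^K$ with
$\sum j_k\le2Ks_2$. With $q$ squarefree and coprime to $W_k$, define
$$
y_{k,j}=(\tau\cL_k)^{-1/2}\sum_{N^{(j-1)\tau}<q\le N^{j\tau}}u_q,\qquad
A(a)=\sum_{\mathbf j\in\mathcal J}\prod_{k=1}^Kw_{j_k}\,y_{k,j_k}(a_k).
$$
We take $K$ so large that $J\tau<\eta^2$. We also require that a sum of $K$
independent variables with law $(w_j^2)$ is at most $2Ks_2-2J$ with probability
at least $1-\eta^{20}$. This is possible by the law of large numbers.

Let $I\subset\{1,\dots,K\}$ with $|I|\le2$. If $P^-(a_i)\ge z_0$ for all
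$i\in I$, then by \eqref{eq:sumphi},
\begin{equation}\label{eq:AI}
A(a)^2=A_I(a)^2\prod_{i\in I}\tau\cL_i ,
\end{equation}
where $A_I$ is obtained from $A$ by replacing each $y_{i,j}$, $i\in I$, by a
constant $1+o(1)$.

We expand $A_I^2$ and use the identity $4yy'=(y+y')^2-(y-y')^2$. By
Lemma~\ref{lem:selberg}(i), $A_I^2$ becomes a linear combination of products
$\prod_{k\notin I}f_k(a_k)$ of non-negative sieve functions. In each product
the levels multiply to at most $N^{2\eta}$. The number of terms and the
coefficients are $O_{J,K}(1)$. The mean of $y_{k,j}y_{k,j'}$ is
$\one_{j=j'}+o(1)$. So, when each $f_k$ is replaced by its mean, $A_I^2$ becomes
\begin{equation}\label{eq:model}
\sum_{(j_k)_{k\notin I}}\ \prod_{k\notin I}w_{j_k}^2
\Bigl(\sum_{(j_i)_{i\in I}:\ \mathbf j\in\mathcal J}\ \prod_{i\in I}w_{j_i}\Bigr)^2+o(1)
=s_1^{2|I|}\bigl(1+O(\eta^{20})\bigr).
\end{equation}
In particular, Proposition~\ref{prop:several}(b) gives
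\begin{equation}\label{eq:mass}
\E\varpi A^2=1+O(\eta^{20}).
\end{equation}

For fixed $0<t<1/2$, let $\nu_t=4t^{-2}\cL_0^{-1}(\sum_{q\le N^{t/2}}u_q)^2$,
with $q$ coprime to $W_0$. This is a sieve function of level $N^t$ and mean
$2/t+o(1)$, and $\varpi\le(1+o(1))\nu_t$ on $\cA'$.

\emph{Step 2: concentration.} Let $G$ be as in Lemma~\ref{lem:fund}. Put
$m=m(G)$ and $Z_G=\lambda^{-1}\sum_{i=1}^KG(a_i)$. We claim that
\begin{equation}\label{eq:BV}
\E\varpi A^2Z_G=m(G)+O(\eta).
\end{equation}

Take $\nu=\nu_{2\eta}$. We use \eqref{eq:AI}, bound $\cL_iG$ by $G^\pm$, and
apply Proposition~\ref{prop:several}(a) and \eqref{eq:model}. The levels
multiply to at most $N^{4\eta+2(1/2-3\eta)}=N^{1-2\eta}$. For $i\ne j$ we obtain
\begin{align*}
\E\nu A^2&=\mean\nu\bigl(1+O(\eta^{20})\bigr),\\
\E\nu A^2G(a_i)&=\mean\nu\,\tau s_1^2\bigl(m+O(\eta^{10})\bigr),\\
\E\nu A^2G(a_i)G(a_j)&\le\mean\nu\,\tau^2s_1^4\bigl(m^2+O(\eta^6)\bigr).
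\end{align*}
On $[1,2N]$ we have $G\le2^{2/\eta^2}$, so $G^2\ll_\eta G$. Therefore
$$
\E\nu A^2(Z_G-m)^2\ll\eta^5+O_\eta(1/\lambda)\ll\eta^5
$$
if $J$ is large enough in terms of $\eta$. By the Cauchy--Schwarz inequality,
$$
\bigl|\E\varpi A^2(Z_G-m)\bigr|^2\ll\E\varpi A^2\cdot\E\nu A^2(Z_G-m)^2\ll\eta^5 .
$$
With \eqref{eq:mass} this proves \eqref{eq:BV}. By linearity, \eqref{eq:BV} also
holds when $-1\le h_d\le1$.

\emph{Step 3: Chen's weights.} Let $z=N^{1/10}$, $y=(2N)^{1/3}$,
$D=N^{1/2-6\eta}$ and $P=\prod_{z_0\le p<z}p$. For $D'=z^s$ with $1<s\le5$, the
linear sieve \cite[Chapters~11 and~12]{FI} provides weights
$\lambda_d^\pm(D')\in\{0,\pm1\}$, supported on the divisors $d\le D'$ of $P$,
such that
\begin{gather*}
\sum_{d\mid x}\lambda_d^-\le\one_{\gcd(x,P)=1}\le\sum_{d\mid x}\lambda_d^+,\\
\sum_d\frac{\lambda_d^-}d\ge(\mathsf f(s)+o(1))\frac{\varphi(P)}P,\qquad
\sum_d\frac{\lambda_d^+}d\le(\mathsf F(s)+o(1))\frac{\varphi(P)}P .
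\end{gather*}
Here $5\mathsf f(5)=\int_1^4\mathsf F(s)\,ds$ and
$s\mathsf F(s)=2e^{\gamma_0}(1+\mathsf h(s))$, where $\mathsf h(s)=0$ for
$s\le3$, and
$$\mathsf h(s)=\int_3^s\frac{\log(v-2)}{v-1}\,dv\le\frac{(s-3)^2}4\qquad(3\le s\le5).$$
We take
$$
G(x)=\one_{P^-(x)\ge z_0}\Bigl(\sum_{d\mid x}\lambda_d^-(D)
-\frac12\sum_{\substack{z\le p<y\\p\mid x}}\ \sum_{d\mid x}\lambda_d^+(D/p)\Bigr).
$$
Let $\mathcal E$ be the set of $p_1p_2p_3\in[N/2,2N]$ with
$z\le p_1<y\le p_2<p_3$. Suppose that $x\in[N/2,2N]$ is squarefree, with
$P^-(x)\ge z$ and $\Omega(x)\ge3$. Then $x$ has at least two prime factors less
than $y$, or it lies in $\mathcal E$. Hence
\begin{equation}\label{eq:chenineq}
\one_{\Omega(x)\le2}\ge G(x)-\tfrac12\one_{\mathcal E}(x)\qquad(N/2\le x\le2N),
\end{equation}
unless $p^2\mid x$ for some $p\ge z$. There are $O(N^{9/10})$ such exceptions.
They are negligible because $\varpi A^2\la1$.

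Since $\varphi(P)/P=10\eta^2+o(1)$, we have $m(G)\ge C_1-O(\eta)$, where
\begin{align*}
C_1&=10e^{-\gamma_0}\Bigl(\mathsf f(5)-\frac12\int_{1/10}^{1/3}\mathsf F(5-10t)\frac{dt}t\Bigr)\\
&=2\log2-\int_3^4\mathsf h(s)\frac{4s-10}{s(5-s)}\,ds
\ge2\log2-\frac32\cdot\frac1{12}>1.26 .
\end{align*}

\emph{Step 4: switching.} For the elements of $\mathcal E$, the pair
$(\log p_1,\log p_2)/\log N$ lies within $o(1)$ of the region
$1/10\le t_1\le1/3\le t_2\le(1-t_1)/2$. We cover these pairs by squares of side
$\eta$, taken from the grid through $(1/10,1/3)$. Summing over their lower left
corners $\mathbf t$, we have in base $b_i$
$$
\cL_i\one_{\mathcal E}\le\sum_{\mathbf t}\frac{1+O(\eta)}{1-t_1-t_2}E_{\mathbf t}.
$$
For each $\mathbf t$ we bound $\varpi$ by $(1+o(1))\nu_t$ with
$t=(1-t_1)/2-3\eta$. Then \eqref{eq:AI}, Proposition~\ref{prop:several}(c) and
\eqref{eq:model} give
\begin{equation}\label{eq:switch}
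\frac1{2\lambda}\E\varpi A^2\sum_{i=1}^K\one_{\mathcal E}(a_i)\le C_2+O(\eta),
\end{equation}
where
$$
C_2=\int_{1/10}^{1/3}\frac2{1-t_1}\int_{1/3}^{(1-t_1)/2}\frac{dt_2\,dt_1}{t_1t_2(1-t_1-t_2)}
=2\int_{1/10}^{1/3}\frac{\log(2-3t)}{t(1-t)^2}\,dt .
$$
The tangent at $t=1/6$ shows that $\log(2-3t)\le0.74-2t$. Hence
$$C_2\le1.48\Bigl(\log\frac92+\frac7{18}\Bigr)-\frac{14}9<1.25 .$$

Combining \eqref{eq:BV}, \eqref{eq:chenineq} and \eqref{eq:switch}, we find for
small $\eta$ that
$$
\frac1\lambda\E\varpi A^2\sum_{i=1}^K\one_{\Omega(a_i)\le2}\ge0.01-O(\eta)>0 .
$$
So for arbitrarily large $N$ there is a prime $p\ge N$ whose reverse in one of
the bases $b_1,\dots,b_K$ has at most two prime factors. This is impossible,
since all these bases are exceptional.\qed

\subsection{Proof of Theorem~\ref{thm:three}}

We use the notation of Section~\ref{sec:one}, and $\E$ is now the average over
$\cA$. Let $\eta=10^{-4}$ and $z=N^\eta$. We take
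$$(k,\xi,r)=(3,\tfrac12,0.062)\qquad\text{or}\qquad(k,\xi,r)=(2,1,0.16),$$
the second choice being allowed when $b\ge12$ and $\kappa_b\le\eta/2$. In both
cases
\begin{equation}\label{eq:range}
4r+\frac1{k+1}\le\xi-\eta .
\end{equation}
Let $\cQ$ consist of all squarefree $q\le N^r$ coprime to $W$, and put
$\nu=\cL^{-1}\Lambda_\cQ^2$. This sieve function has level $N^{2r}$ and mean
$r+o(1)$. Let $g$ be given by Proposition~\ref{prop:one} for $f=\nu$ and a small
$\eps$. By \eqref{eq:I}, Lemma~\ref{lem:selberg} and \eqref{eq:sumphi},
\begin{align}
\E\nu(a)\nu(\rev a)&\ge(r-\eps)r+o(1),\label{eq:total}\\
\E\omega_z(a)\nu(a)\nu(\rev a)&\le(r+\eps)\eta+o(1).\label{eq:small}
\end{align}

Let $\mathcal X$ be the set of $a=pl\in\cA$ with $z\le p<P^-(l)$ and
$\Omega(l)\ge k$. For such $a$ we have $p\le N^{1/(k+1)}$. Since
$\sum_{q\in\cQ}|u_q(l)|\la1$ and $u_p(l)=1/(p-1)$, the identity \eqref{eq:Qp}
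gives
$$
\Lambda_\cQ(pl)=\sum_{q\in\cQ,\ pq>N^r}u_q(l)+O(N^{-\eta/2}).
$$
We square this, and separate the variables in the three conditions $p<P^-(l)$,
$pq>N^r$ and $pq'>N^r$ by Perron's formula. At the cost of a factor $\la1$, the
sum $\sum_{a\in\mathcal X}\nu(a)g(\rev a)$ reduces to sums \eqref{eq:II} with
$m=p$. By \eqref{eq:range} it is $o(N)$. Therefore
\begin{equation}\label{eq:many}
\E\one_{\mathcal X}(a)\nu(a)\nu(\rev a)\le(r+\eps)\bigl(r-\E\nu\one_{\Omega\le k}\bigr)+o(1).
\end{equation}

We now bound $\E\nu\one_{\Omega\le k}$ from below. If $P^-(a)>N^r$, then
$\Lambda_\cQ(a)=(r+o(1))\cL$. If $a$ has exactly one prime factor $N^t\le N^r$,
with $t$ bounded away from $0$, then $\Lambda_\cQ(a)=(t+o(1))\cL$ by
\eqref{eq:Qp}. We apply the prime number theorem in progressions modulo $W$. Up
to $o(1)$, the primes contribute $r^2$. The products of two primes contribute at
least
$$
\int_0^{1/2}\frac{\min(t,r)^2}{t(1-t)}\,dt\ge r^2\Bigl(\frac12+\log\frac{1-r}r\Bigr).
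$$
The products $p_1p_2p_3$ with $p_1<p_2<p_3$ and $p_2>N^r$ contribute at least
$$
\int_0^r\frac t{1-t}\log\frac{1-t-r}r\,dt+r^2\int_2^{1/r-1}\frac{\log(v-1)}v\,dv .
$$
For $k=2$, the first two contributions add up to at least
$r^2(\frac32+\log5.25)>0.505\,r$. For $k=3$, we use $1/r>16$ and
$\log(v-1)\ge\log v-1/(v-1)$. The three contributions add up to at least
$$
r^2\Bigl(\frac32+\log15+\frac{\log14}2+\frac{\log^215-\log^22}2-\log2\Bigr)
>8.25\,r^2>0.505\,r .
$$

Call $a\in\cA$ \emph{defective} if $P^-(a)<z$ or $\Omega(a)>k$. A defective $a$
has $\omega_z(a)\ge1$, or lies in $\mathcal X$, or is one of the
$O(N^{1-\eta})$ multiples of some $p^2$ with $p\ge z$. Recall that reversal is
an involution of $\cA$. By \eqref{eq:total}, \eqref{eq:small} and
\eqref{eq:many}, the $a$ for which neither $a$ nor $\rev a$ is defective
contribute at least
$$
(r-\eps)r-2(r+\eps)(\eta+0.495\,r)+o(1)=r(0.01\,r-2\eta)-O(\eps)+o(1)
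$$
to $\E\nu(a)\nu(\rev a)$. This is bounded below by a positive constant when
$\eps$ is small. For these $a$ we have $\nu(a)\nu(\rev a)\ll n^2$, since $a$ and
$\rev a$ have at most $k$ prime factors. There are therefore $\gg b^n/n^2$ of
them.\qed

\end{document}
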